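\documentclass[11pt,oneside]{amsart}
\usepackage[margin=23mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Bilinear averages along powers and polynomials]{Pointwise ergodic theorems for bilinear averages along all powers and all polynomial orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every real $c>0$, every invertible probability-preserving system and all bounded $f,g$, we show that the averages
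\[
\frac1N\sum_{n=1}^Nf(T^{\lfloor n^c\rfloor}x)g(T^{-\lfloor n^c\rfloor}x)
\]
converge almost everywhere. This was known for $c<7/6$. More generally, we treat the orbits $(a\lfloor h(n)\rfloor,b\lfloor h(n)\rfloor)$, where $h$ is a smoothly varying function of non-integer index or any integer polynomial. The case $h(n)=n^2$ answers a question of Fornal and Krause.
\end{abstract}
\maketitle

\section{Introduction}
By a \emph{system} we mean a probability space $(X,\mathcal B,\mu)$ with an invertible measure-preserving map $T$, and $a,b$ always denote distinct nonzero integers. Bourgain's double recurrence theorem \cite{B90} says that for $f,g\in L^\infty_\mu(X)$ and $h(n)=n$ the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^Nf(T^{a\lfloor h(n)\rfloor}x)\,g(T^{b\lfloor h(n)\rfloor}x)
\end{equation}
converge for $\mu$-a.e. $x\in X$.

Sparse orbits of distinct degrees are by now well understood, through the work of Krause, Mirek and Tao \cite{KMT} and of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}; see \cite{Mo} for a Piatetski-Shapiro variant. The averages \eqref{avg} are modulation invariant, and those methods do not apply to them. Daskalakis \cite{D1} proved convergence for $h(n)=n^c$ with $1<c<23/22$ and $(a,b)=(1,-1)$; see also \cite{D2}. Fornal and Krause \cite{FK} treated the primes and extended the range to $c<7/6$, which is the best range we know of. For polynomials of degree at least two, the problem is described as out of reach in \cite{D1}, and the case of the squares is Problem~4 in \cite{FK}.\footnote{A polynomial result is announced in the earlier preprint \cite{EA}. Both \cite{D1} and \cite{FK} regard the problem as open, and we make no use of \cite{EA}.}

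We remove the restriction on $c$.

\begin{theorem}\label{powers}
Let $c>0$ be any real number and let $h(n)=n^c$. For every system and all $f,g\in L^\infty_\mu(X)$, the averages \eqref{avg} converge for $\mu$-a.e. $x\in X$.
\end{theorem}

This is deduced from two more general theorems, one for non-integer and one for integer exponents. The first concerns the following class.

\begin{definition}
A smooth function $h\colon[1,\infty)\to(0,\infty)$ is \emph{smoothly varying of index $c$} if for every $j\ge1$
\[
\lim_{x\to\infty}x^jh^{(j)}(x)/h(x)=c(c-1)\cdots(c-j+1).
\]
\end{definition}

Examples are the functions equal for large $x$ to $x^c\log^\alpha x$, to $x^c\exp(\alpha\log^\beta x)$ with $0<\beta<1$, or to $x^c\log\cdots\log x$.

\begin{theorem}\label{frac}
Let $h$ be smoothly varying of index $c\in(1,\infty)\setminus\Z$. For every system and all $f,g\in L^\infty_\mu(X)$, the averages \eqref{avg} converge for $\mu$-a.e. $x\in X$ to
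\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^Nf(T^{an}x)g(T^{bn}x).
\]
\end{theorem}

\begin{theorem}\label{poly}
Let $h\in\Z[n]$. For every system and all $f,g\in L^\infty_\mu(X)$, the averages \eqref{avg} converge for $\mu$-a.e. $x\in X$.
\end{theorem}

The class $\mathcal R_c$ of \cite{D1} asks for fewer derivatives than ours and allows functions such as $x\log x$. Theorem~\ref{frac} does not cover those cases.

\subsection{Strategy}
The proof in \cite{D1} estimates a Gowers norm of the kernel, which requires a fairly dense orbit. We estimate norms of the functions. Section~\ref{red} states the two estimates on $\Z$ from which the theorems follow.

In Section~\ref{gow} we control a single average by a global Gowers norm. PET induction \cite{Be} gives only a local norm, and we enlarge its scale by a smoothing argument modelled on that of Frantzikinakis and Kuca \cite{FrK}, using the dual--difference interchange of Peluse and Prendiville \cite{PP}. In Section~\ref{inv} we descend to linear phases with quasi-polynomial bounds. The inputs are the inverse theorem of Leng, Sah and Sawhney \cite{LSS} and Leng's equidistribution theorem \cite{Le}. The replacement of functions by nilsequences through ``stashing'' \cite{Ma} follows Peluse, Sah and Sawhney \cite{PSS} and Altman and Sawhney \cite{AS}. For non-integer $c$ the resulting saving is summable over dyadic scales, and Theorem~\ref{frac} follows.

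For polynomials the arithmetic of $h$ prevents such a saving, and we need a maximal estimate. Like \cite{B90} and \cite{FK}, we decompose $f$ according to the size of its local Fourier coefficients. The main new step is in Section~\ref{few}. If $f$ has $M$ frequencies, then the averages at all large scales factor through one positive average at a fixed scale, at a cost of $\log^{O(1)}M$. The $\ell^p$-improving property of that average then shows that only a few scales matter. The factorization uses low-diameter graph decompositions \cite{LS} and the dyadic splitting familiar from triangular truncation \cite{KP}. Section~\ref{max} combines this with a stopping time argument, and Section~\ref{fin} returns to the dynamical system.

\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ for $A\lesssim B\lesssim A$. The large constant $C$ and the small constant $\chi>0$ may change from line to line. All constants may depend on $h,a,b$ and on the cutoff $\phi$ fixed below. We put $e(x)=e^{2\pi ix}$, $e_\xi(x)=e(\xi x)$, $[N]=\Z\cap[1,N]$ and $\|x\|=\operatorname{dist}(x,\Z)$, and $\E$ denotes an average. For an interval $I\subset\Z$, the norms $L^p(I)$ are normalized, and
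\[
\|f\|_{u(I)}=\sup_{\xi\in\T}\ \sup_{I'\subset I\text{ interval}}\frac1{|I|}\Big|\sum_{x\in I'}f(x)e(\xi x)\Big|.
\]
Let $\Delta_yf(x)=f(x)\overline{f(x+y)}$, iterated when $y$ is a vector. Gowers norms are normalized. The Fourier multiplier $\Pi[m]$ sends $e_\zeta$ to $m(\zeta)e_\zeta$. For a measure $\nu$ on $\Z$ let
\[
\wh\nu(\theta)=\sum_m\nu(m)e(m\theta),\qquad A_\nu(f,g)(x)=\sum_m\nu(m)f(x+am)g(x+bm).
\]
We use the same sign for the Fourier transform of a density on $\mathbb R$. We set $(a_0,a_1,a_2)=(0,a,b)$. Finally, $\mathcal V^r(F_k)$ is the pointwise $r$-variation of the sequence $(F_k)$ plus $\sup_k|F_k|$.

\section{Main reduction}\label{red}
Fix a countable family $\mathscr C$ of smooth probability densities, compactly supported in $(1,2)$, whose span is dense in $L^1(1,2)$.

\begin{lemma}\label{lac}
Let $(z_n)$ be bounded. If $2^{-k}\sum_n\phi(n/2^k)z_n\to z$ for every $\phi\in\mathscr C$, then $\E_{n\in[N]}z_n\to z$.
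\end{lemma}
\begin{proof}
Testing against the dyadic dilates of $\mathscr C$ shows that the functions $t\mapsto z_{\lceil2^kt\rceil}$ tend to $z$ weak-$*$ in $L^\infty(0,\infty)$. The convergence is uniform on the compact set $\{1_{[0,t]}:1\le t\le2\}\subset L^1$.
\end{proof}

Fix $\phi\in\mathscr C$. We speak of the \emph{fractional case} when $h$ is as in Theorem~\ref{frac}. In the \emph{polynomial case} we may assume that $h$ has degree $c=d\ge1$ and leading coefficient $h_d>0$, changing the signs of $a,b$ if necessary. We then let $\nu_k=2^{-k}\sum_n\phi(n/2^k)\delta_{h(n)}$. The theorems will be derived from the next two propositions.

\begin{proposition}\label{keyfrac}
In the fractional case, suppose that $\gcd(a,b)=1$, and put
\[
B_N^\tau(f,g)(x)=\frac1N\sum_{n\in\Z+\tau}\phi(n/N)f(x+a\lfloor h(n)\rfloor)g(x+b\lfloor h(n)\rfloor).
\]
For all large $N$, all $\tau\in[0,1]$ and all $1$-bounded $f,g\colon\Z\to\mathbb C$,
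\[
\|B_N^0(f,g)-B_N^\tau(f,g)\|_{L^1([h(N)])}\lesssim\exp(-\log^\chi N).
\]
\end{proposition}

\begin{proposition}\label{keypoly}
In the polynomial case, for every $\eps>0$ there is $\kappa>0$ with the following property. Let $f,g\colon\Z\to\mathbb C$ be $1$-bounded and let $k_1\in\mathbb N$. The set of $x\in\Z$ for which some $k\le k_1$ satisfies
\[
|A_{\nu_k}(f,g)(x)|>\eps\quad\text{and}\quad\|f\|_{u(I)}\le\kappa\ \text{ for all intervals $I\ni x$ with $|I|\ge2^k$}
\]
has upper density at most $\eps$.
\end{proposition}

We now collect the linear estimates needed in the polynomial case. Put $D=2^d$. The first is the variational form of Bourgain's multi-frequency lemma; see \cite[Proposition~3.2]{Kr} and \cite[Section~3]{ZK}.

\begin{theorem}\label{multi}
Let $r>2$ and $0<\rho<1/100$. Let $R_k$, $k\ge0$, be the $\rho D^{-k}$-neighbourhood of a set of $n$ points of $\T$ whose mutual distances exceed $100\rho$. Then $\|\mathcal V^r(\Pi[1_{R_k}]F)\|_{\ell^2}\lesssim_r\log^2(2n)\|F\|_{\ell^2}$.
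\end{theorem}

Let $\Phi$ be the density of the image of $\phi(t)\,dt$ under $t\mapsto h_dt^d$, and let $\Phi_k(m)=D^{-k}\Phi(D^{-k}m)$. Let $\Theta_R\subset\T$ be the set of rationals with denominator at most $R$. For $\vartheta$ with denominator $q$, the sum $S(\vartheta)=\E_{n\in[q]}e(\vartheta h(n))$ is $O(q^{-\chi})$. Given a large integer $w$ and $k\ge w^2$, define the positive measures
\[
\wt\nu_k(m)=\Phi_k(m)\,|\{n\in[w!]:h(n)\equiv m\bmod w!\}|,\qquad\sigma_k=w!\,\Phi_k1_{w!\Z}.
\]
Splitting $n$ into residue classes modulo $w!$ gives
\begin{equation}\label{transl}
\|\wt\nu_k-\nu_s*\sigma_k\|_{\ell^1}\lesssim D^{s-k}+w!\,2^{-s}\qquad(s\le k).
\end{equation}
The symbol $\omega_k$ stands for either $\nu_k$ or $\wt\nu_k$. Accordingly, $S_\omega(\vartheta)$ is $S(\vartheta)$ or $S(\vartheta)1_{w!\vartheta=0}$, and
\[
\omega_k^R(m)=\Phi_k(m)\sum_{\vartheta\in\Theta_R}S_\omega(\vartheta)e(-m\vartheta).
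\]
Below, $a'$ is any of the differences $a_i-a_{i'}$ with $i\ne i'$. Fix an integer $C_0$ such that $|a'm|\le C_0D^k$ on the supports of $\nu_k$ and $\Phi_k$.

\begin{lemma}\label{linear}
The following hold uniformly in $w$.
\begin{enumerate}
\item[(i)] For $R\ge1$, we have $\|\sup_{k:\,2^k\ge R^C}|\Pi[\wh\omega_k-\wh\omega_k^R]F|\|_{\ell^2}\lesssim R^{-\chi}\|F\|_{\ell^2}$.
\item[(ii)] There is $C_1\ge1$, and for each $K\ge1$ an operator $\mathcal M_K$ with $\|\mathcal M_KF\|_{\ell^2}\lesssim K^{-1}\|F\|_{\ell^2}$, such that for $F\ge0$ and all $k$
\[
\sum_m\omega_k(m)F(x+a'm)\lesssim K^{C_1}\E_{|y-x|\le C_0D^k}F(y)+\mathcal M_KF(x).
\]
\item[(iii)] There is $p_0\in(1,2)$ such that the average in \textup{(ii)} is bounded from $L^{p_0}(I)$ to $L^{p_0'}(I)$ whenever $|I|\simeq D^k$. In particular, for $F,F'$ supported in such an $I$,
\[
\|A_{\omega_k}(F,F')\|_{\ell^1}\lesssim|I|\,\|F\|_{L^{p_0}(I)}\|F'\|_{L^{p_0}(I)}.
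\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $\nu_k$, part (i) comes from Bourgain's argument in \cite[Sections~5--6]{B89}, summarized in \cite[Section~3]{Kr}. With a smooth cutoff $\psi$ equal to $1$ near $0$, it gives
\[
\wh\nu_k(\theta)=\sum_{s\ge0}\ \sum_{\vartheta\in\Theta_{2^s}\setminus\Theta_{2^{s-1}}}S(\vartheta)\wh\Phi(D^k(\theta-\vartheta))\psi(10^s(\theta-\vartheta))+O(2^{-\chi k}).
\]
By Theorem~\ref{multi} and a square function, any part of the $s$-th inner sum has maximal norm $O((s+1)^22^{-\chi s})$. The terms with $\vartheta\in\Theta_R$ add up to $\wh\nu_k^R+O(R^CD^{-k})$. This proves (i) for $\nu_k$.

Next, $\wt\nu_k-\wt\nu_k^R=\Phi_kv$, where $v$ is $w!$-periodic with Fourier coefficients $O(R^{-\chi})$, and $v=0$ if $R\ge w!$. Let $\varphi(m)=(1-|m|/w!)_+/w!$. Then $\|\Phi_kv-\sigma_k*(\varphi v)\|_{\ell^1}\lesssim(w!)^2D^{-k}$. Also $|\wh{\varphi v}|\lesssim R^{-\chi}$, since the translates of $\wh\varphi\ge0$ by multiples of $1/w!$ sum to $1$. The Hardy--Littlewood inequality on cosets of $w!\Z$ completes (i).

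Part (ii) follows from (i) with $R=K^{1/\chi}$. Indeed $|\omega_k^R|\lesssim R^2D^{-k}$, and $\omega_k\lesssim R^{O(1)}D^{-k}$ at the scales omitted from (i). For subsets of $I$ of densities $\alpha$ and $\beta$, part (ii) bounds the normalized bilinear form by $K^{C_1}\alpha\beta+K^{-1}(\alpha\beta)^{1/2}$. The best $K$ gives $(\alpha\beta)^{1/2+\chi}$, and (iii) follows by summing over dyadic level sets.
\end{proof}

\section{Gowers norm bounds}\label{gow}
In this section and the next we treat both cases together. Let $N$ be large. In the polynomial case take $L=1$ and $\tau=0$. In the fractional case take $\tau\in[0,1]$ and $L=N^{C_2}$, where the integer $C_2\ge3$ will be chosen in Section~\ref{inv}. Put $Y=Lh(N)$ and $m(n)=\lfloor Lh(n)\rfloor$, and define
\[
\nu=\nu^\tau=\frac1N\sum_{n\in\Z+\tau}\phi(n/N)\,\E_{0\le t<L}\delta_{m(n)-t},\qquad
\Lambda(f_0,f_1,f_2)=\frac1Y\sum_{x,m}\nu(m)\prod_{i=0}^2f_i(x+a_im).
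\]
The average in $t$ will eventually reproduce the integer part. Our estimates for $\Lambda$ use only that the $a_i$ are distinct, so the three indices play symmetric roles. Throughout, $\delta>0$ is small.

\begin{lemma}\label{expsum}
If $|\wh\nu(\theta)|\ge\delta$, then $\|q\theta\|\le\delta^{-C}/Y$ for some $q\in[\delta^{-C}]$. In the fractional case, $\|\wh{\nu^0}-\wh{\nu^\tau}\|_\infty\lesssim N^{-\chi_0}$, where $\chi_0>0$ depends only on $c$.
\end{lemma}
\begin{proof}
The polynomial case is Weyl's estimate \cite[Section~4]{GT}. In the fractional case let $Z=|\beta|h(N)$ and
\[
s^\tau(\beta)=\frac1N\sum_{n\in\Z+\tau}\phi(n/N)e(\beta h(n)).
\]
If $Z\le N^{1/2}$, then $s^\tau(\beta)=\int\phi(t)e(\beta h(Nt))\,dt+O(N^{-1/2})$, and the integral is $O(1/Z)$. If $N^{1/2}\le Z\le N^{c+2}$, choose $i\ge2$ with $ZN^{-i}\in[N^{-3/2},N^{-1/2}]$. Van der Corput's $i$-th derivative test \cite[Theorem~5.13]{Ti} gives $s^\tau(\beta)=O(N^{-\chi_0})$. For $|\theta|\le1/2$ we have
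\[
\wh\nu(\theta)=s^\tau(L\theta)\,\E_{0\le t<L}e(-t\theta)+O(1/L),
\]
and the average in $t$ is $O(1/|L\theta|)$. Both claims follow, the first being trivial when $\delta\le N^{-\chi}$.
\end{proof}

For the rest of this section, $x$ ranges over a cyclic group $\G$ of order $\simeq Y$.

\begin{proposition}\label{control}
There is $s_0\ge1$, depending only on $c$, with the following property. If $f_0,f_1,f_2$ are $1$-bounded, $|\Lambda(f_0,f_1,f_2)|\ge\delta$ and $N\ge\delta^{-C}$, then $\|f_i\|_{U^{s_0+1}(\G)}\ge\delta^C$ for each $i$.
\end{proposition}

The proof uses three lemmas, in all of which we assume $N\ge\delta^{-C}$. Let $\mathcal F(H)$ be the set of $1$-bounded functions whose spectrum lies in some arc of length $1/H$. Define the nonnegative quantities
\[
\mathcal N^H_{s,t}(f)=\E_{x\in\G}\,\E_{y,y'\in[H]^s\times\G^t}\Delta_{y-y'}f(x).
\]

\begin{lemma}\label{gvn}
Let $H\gtrsim N$, let $k\ge1$ be bounded, and let $c_1,\dots,c_k$ be nonzero integers of size at most $1/\delta$. If $F,F_l,\varphi$ are $1$-bounded and
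\[
\Big|\E_xF(x)\frac1H\sum_{|y|\le H/\delta}\varphi(y)\prod_{l=1}^kF_l(x+c_ly)\Big|\ge\delta,
\]
then $\mathcal N^H_{k+1,0}(F)\ge\delta^C$.
\end{lemma}
\begin{proof}
Put $c_0=1$ and extend $\varphi$ by zero. Replace $(x,y)$ by $(x+\sum_{l\ge0}c_ly_l,\ y-\sum_{l\ge1}y_l)$ and average over $y_l\in[\delta H/2]$. The factor $\varphi$ is independent of $y_0$, and $F_l$ is independent of $y_l$. Cauchy--Schwarz in each $y_l$ therefore gives
\[
\E_x\E_{y_l,y_l'}\Delta_{c_0(y_0-y_0'),\dots,c_k(y_k-y_k')}F(x)\ge\delta^C.
\]
This average remains nonnegative when any one difference is fixed. The law of each difference is at most $\delta^{-C}$ times the law of a difference of two elements of $[H]$. So we may replace these laws one at a time.
\end{proof}

\begin{lemma}\label{pet}
Let $1\le j\le\lceil c\rceil$ and $H=Y/N^j$. If $f_0,f_1,f_2\in\mathcal F(\delta H)$ and $|\Lambda(f_0,f_1,f_2)|\ge\delta$, then $\mathcal N^{HN}_{s,0}(f_i)\ge\delta^C$ for each $i$, where $s\ge2$ depends only on $j$.
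\end{lemma}
\begin{proof}
By Bernstein's inequality, $f_i=e_{\xi_i}F_i$ with $F_i$ of Lipschitz constant $O(1/(\delta H))$. Fix the variable $t$ by pigeonholing. Let $\Z[z]$ act on sequences by $zm(n)=m(n+1)$, and put $\partial=z-1$. We have an inequality of the form
\begin{equation}\label{petform}
\Big|\E_x\frac1N\sum_{N\le n\le2N}\varphi(n)\prod_lF_l(x+\varsigma_lm(n))\Big|\ge\delta^C.
\end{equation}
Here $\varphi$ is $1$-bounded, the $F_l$ are $1$-bounded and $\delta^{-C}/H$-Lipschitz, and the $\varsigma_l\in\Z[z]$ have degree and coefficients at most $\delta^{-C}$. One factor, the \emph{target}, is a translate of $F_i$. For $n\simeq N$,
\begin{equation}\label{diffs}
|\partial^{j-1}m(n)|\lesssim HN,\qquad\partial^jm(n)\simeq H,\qquad|\partial^{j+1}m(n)|\lesssim H/N.
\end{equation}

Attach to the $l$-th factor the polynomial $p_l=\varsigma_l(n^j)$, taken modulo constants. If $p_l=p_{l'}$, then $\partial^j$ divides $\varsigma_l-\varsigma_{l'}$. By \eqref{diffs}, after restricting $\varphi$ to a suitable interval of length $\delta^CN$, we may replace $(\varsigma_l-\varsigma_{l'})m(n)$ by a constant and merge the two factors. Translating $x$ subtracts any chosen $p_l$ from all the polynomials. Cauchy--Schwarz in $x$ and van der Corput's inequality remove the factor with $p_l=0$, and replace every other $p$ by the pair $p$, $p(\cdot+y)$. The shift $y\le\delta^{-C}$ can be chosen outside any set of bounded size. All these operations preserve the form \eqref{petform}.

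We can thus run Bergelson's PET induction \cite{Be}. Start with a non-target polynomial equal to $0$. Suppose the target $p^*$ has the maximal degree, and that this is at least $2$. Choose a nonzero $q$ in the family of minimal degree, with a leading term different from that of $p^*$ if possible. Pass to the family of all $p-q$ and $p(\cdot+y)-q$ with $p\ne0$, with target $p^*(\cdot+y)-q$. For all but boundedly many $y$, the new target has maximal degree and differs from all the other polynomials. The numbers of distinct leading terms, listed from the highest degree down, decrease lexicographically, and the size of the family at most doubles. Hence the family becomes linear after $O_j(1)$ steps.

Now subtract the target and freeze the multiples of $\partial^j$ as before. We obtain \eqref{petform} with $\varsigma_l=c_l\partial^{j-1}$, where $c_l=0$ only for the target. By the Lipschitz bounds, we may add to $\partial^{j-1}m(n)$ a uniformly distributed integer in $[0,\delta^CH]$. By \eqref{diffs}, the resulting variable is $O(HN)$ and has point masses at most $\delta^{-C}/(HN)$. Lemma~\ref{gvn} completes the proof; we add constant factors if needed, so that their number depends only on $j$.
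\end{proof}

Call $H=H(N)$ \emph{good} if, for some fixed $s$, the conditions $f_i\in\mathcal F(\delta H)$ and $|\Lambda(f_0,f_1,f_2)|\ge\delta$ imply $\|f_i\|_{U^s}\ge\delta^C$ for each $i$.

\begin{lemma}\label{smooth}
Let $H'\gtrsim N$ be good. Suppose that, for some fixed $s$, the conditions $f_i\in\mathcal F(\delta H)$ and $|\Lambda(f_0,f_1,f_2)|\ge\delta$ imply $\mathcal N^{H'}_{s,0}(f_i)\ge\delta^C$ for each $i$. Then $H$ is good.
\end{lemma}
\begin{proof}
Let $U^{s'}$ be the norm associated with $H'$. We first show that, for $1$-bounded $u,g_1,g_2$ with $u$ of Lipschitz constant $O(1/H')$,
\begin{equation}\label{ping}
|\Lambda(u,g_1,g_2)|\ge\delta\quad\Longrightarrow\quad\|g_2\|_{U^{s'}}\ge\delta^C.
\end{equation}
Let $n=\lfloor\delta^CH'\rfloor$ and $\psi(\theta)=(1-n\|\theta\|)_+$. We may replace $u$ by $\Pi[\psi]u$. For $l\in\Z/n\Z$ put $g_{i,l}=\Pi[\psi(\cdot-l/n)]g_i$, so that $g_i=\sum_lg_{i,l}$. The kernel of $\psi$ is nonnegative and has mass $1/n$ on each residue class modulo $n$. Parseval's identity on $\Z/n\Z$ thus gives $\sum_l|g_{i,l}|^2\le1$ pointwise. Comparing spectra, we find $l_0$ with $|\sum_l\Lambda(u,g_{1,l},g_{2,l_0-l})|\gtrsim\delta$.

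Let $\mathcal S$ be the set of $l$ with $\|g_{1,l}\|_2\le\eps$. Put $G_{l,l'}=g_{1,l}\overline{g_{1,l'}}$ and $G'_{l,l'}=g_{2,l_0-l}\overline{g_{2,l_0-l'}}$. Removing $u$ by Cauchy--Schwarz, we get
\[
\Big|\sum_{l\in\mathcal S}\Lambda(u,g_{1,l},g_{2,l_0-l})\Big|^2\lesssim\sum_{\theta\in\wh\G}|\wh\nu((a_2-a_1)\theta)|\sum_{l,l'\in\mathcal S}|\wh G_{l,l'}(-\theta)\,\wh G'_{l,l'}(\theta)|.
\]
The $\theta$ where the first factor is at most $\kappa$ contribute $O(\kappa)$, by Parseval and the pointwise bound. By Lemma~\ref{expsum} there are at most $\kappa^{-C}$ other $\theta$. Each contributes $O(\eps^2)$, because $\theta$ and $l$ determine $l'$ up to $O(1)$ choices. Take $\kappa=\delta^3$ and $\eps=\delta^C$. At most $\eps^{-2}$ indices lie outside $\mathcal S$, so $|\Lambda(u,g_{1,l},g_{2,l_0-l})|\ge\delta^C$ for one of them. All three functions lie in $\mathcal F(\delta^CH')$. Hence $\|g_2\|_{U^{s'}}\ge\|g_{2,l_0-l}\|_{U^{s'}}\ge\delta^C$, which is \eqref{ping}.

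We next show that control by $\mathcal N^{H'}_{s,t}$, with $s\ge1$, implies control by $\mathcal N^{H'}_{s-1,t+s'}$. Iterating this proves the lemma. Let
\[
F=\sum_m\nu(m)F_m,\qquad F_m(x)=f_1(x+(a_1-a_0)m)f_2(x+(a_2-a_0)m).
\]
Then $\overline F/C\in\mathcal F(\delta H/2)$ and $\Lambda(\overline F,f_1,f_2)\gtrsim\delta^2$, so $\mathcal N^{H'}_{s,t}(F)\ge\delta^C$. Put $\Omega=[H']^{s-1}\times\G^t$. Separating one local direction and fixing $y^0\in\Omega$, we obtain
\[
|\E_{y\in\Omega}\E_x\,u_y(x)\Delta_{y-y^0}F(x)|\ge\delta^C
\]
with $1$-bounded, $O(1/H')$-Lipschitz functions $u_y$. Expand as $\sum_m\nu(m)F_m$ the one copy of $F$ that depends on every coordinate of $y$. Cauchy--Schwarz in each coordinate removes the other copies and yields
\[
\E_{y,y'\in\Omega}|\Lambda(u_{y,y'},\Delta_{y-y'}f_1,\Delta_{y-y'}f_2)|\ge\delta^C.
\]
Here $u_{y,y'}$ is a product of boundedly many translates and conjugates of the $u_y$. Now \eqref{ping} gives $\mathcal N^{H'}_{s-1,t+s'}(f_2)\ge\delta^C$. The other indices are symmetric.
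\end{proof}

\begin{proof}[Proof of Proposition~\ref{control}]
The scale $Y$ is good, since a function in $\mathcal F(\delta Y)$ has $O(1/\delta)$ frequencies. By Lemmas~\ref{pet} and \ref{smooth}, $Y/N^j$ is good for each $j\le\lceil c\rceil$. In the polynomial case $Y/N^d\simeq1$, and we are done. In the fractional case $L\ge Y/N^{\lceil c\rceil}$, so $L$ is good. Fixing $n$ and applying Lemma~\ref{gvn} to the average in $t$ controls arbitrary $1$-bounded functions by $\mathcal N^L_{3,0}$. Lemma~\ref{smooth} then shows that $1$ is good. The orders of all the norms used depend only on $\lceil c\rceil$, and in particular not on $C_2$.
\end{proof}

\section{Single-scale estimates}\label{inv}
In the polynomial case put $R=N$. In the fractional case put
\[
i_0=\lceil c\rceil+1,\quad\eps_0=\min\Big(\frac{\chi_0}2,\frac1{4i_0+4}\Big),\quad R=N^{1-\eps_0},\quad d_0=\Big\lceil\frac{c+2}{\eps_0}\Big\rceil,\quad C_2=d_0+(s_0+2)i_0.
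\]
Let $W=YR/N$. All functions are now supported in $I_N=\Z\cap[-CY,CY]$, and norms are normalized on $I_N$. We partition $I_N$ into intervals of length $\simeq W$, called \emph{cells}.

The letter $\M$ denotes a quantity $\exp(\log^C(1/\delta))$, where $C$ may grow from one occurrence to the next. We may replace $\delta$ by $1/\M$ a bounded number of times. Two functions $f,\psi$ \emph{correlate} on an interval $I$ if $|\E_If\psi|\ge1/\M$; by default $I=I_N$.

\begin{proposition}\label{inverse}
There is $p<\infty$ with the following property. Suppose that two of $f_0,f_1,f_2$ are $1$-bounded and that the third has $L^p$ norm at most $1$. If $|\Lambda(f_0,f_1,f_2)|\ge\delta$ and $N\ge\M$, then each $f_i$ correlates with a $1$-bounded function which is a multiple of a linear phase on each of $O(N/R)$ intervals partitioning $I_N$.
\end{proposition}

We may assume that $N$ exceeds any fixed power of the quantities $\M$ that occur. Call $\beta\in\mathbb R$ \emph{$Z$-major} if $\|q\beta\|\le\M/Z$ for some $q\in[\M]$. This property is preserved by linear combinations with rational coefficients of bounded height. Moreover,
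\begin{equation}\label{small}
\text{if $\beta$ is $Z$-major and $|\beta|\lesssim N^{-1/2}$, then $|\beta|\le\M/Z$.}
\end{equation}
For $n_0\in[N,2N]\cap(\Z+\tau)$ let $Q(r)=h(n_0+r)-h(n_0)$ in the polynomial case. In the fractional case let
\[
Q(r)=\sum_{i=1}^{d_0}\lfloor Lh^{(i)}(n_0)/i!\rfloor r^i,
\]
so that $m(n_0+r)=m(n_0)+Q(r)+O(L/N)$ for $0\le r\le R$. In both cases the coefficient of $r^i$ is an integer of size $O(YN^{-i})$, and so of size $O(WR^{-i})$.

\begin{lemma}\label{arith}
Let $p_0,p_1,p_2$ be real polynomials of degree at most $s_0$, and put $\pi(x,m)=\sum_ip_i(x+a_im)$. Suppose that the coefficient of each nonconstant monomial $x^lr^it^j$ in $\pi(x,Q(r)-t)$ is $W^lR^iL^j$-major, where $t=0$ in the polynomial case. Then for $k\ge1$ the coefficients of $x^k$ in $\sum_ip_i$ and in $\sum_ia_ip_i$ are $W^k$-major. For $k\ge2$ the same holds for each $p_i$.
\end{lemma}
\begin{proof}
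Write $p_i=\sum_k\alpha_{i,k}x^k$ and $\pi=\sum_lx^l\pi_l(m)=\sum_{l,j}\pi_{l,j}x^lm^j$. Then
\begin{equation}\label{vand}
\pi_{l,j}=\binom{l+j}j\sum_ia_i^j\alpha_{i,l+j}.
\end{equation}
Since the Vandermonde matrix of the $a_i$ is invertible, it suffices to show that $\pi_{l,j}$ is $W^{l+j}$-major for $(l,j)\ne(0,0)$.

In the polynomial case, the coefficient of $x^lr^{dj}$ is $h_d^j\pi_{l,j}$ plus a combination of the $\pi_{l,j'}$, $j'>j$, with integer coefficients $O(N^{d(j'-j)})$. Downward induction on $j$ gives the claim.

In the fractional case, the monomials with $i=0$ show that $\pi_{l,j}$ is $W^lL^j$-major. Multiply $\pi$ by a suitable integer in $[\M]$, and subtract an integer polynomial and a constant. We may then assume $|\pi_{l,j}|\le\M W^{-l}L^{-j}$, with \eqref{vand} holding modulo $1$. Note that $1\le W/L\le N^c$.

Let $l\ge1$. The coefficients of $\pi_l\circ Q$ are at most $\M W^{-1}(W/L)^{s_0}\le1/N$. So \eqref{small} gives $|\pi_l\circ Q|\le\M W^{-l}$ on the real interval $[0,R]$. As $Q([0,R])\supset[0,\chi W]$, we get $|\pi_{l,j}|\le\M W^{-l-j}$. For $k\ge3$, using \eqref{vand} with $l+j=k$ and $j=0,1,2$ shows that each $\alpha_{i,k}$ is $W^k$-major. Hence $|\pi_{0,k}|\le\M W^{-k}$, by \eqref{vand} and \eqref{small}.

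The terms estimated so far satisfy the hypothesis by themselves, so we may discard them. We are left with $\pi=\beta m^2+\gamma m$. Applying \eqref{small} to the coefficient of $rt$ gives $|\beta|\le\M/(WL)$. Therefore
\[
Z\coloneqq|\beta|Y^2+|\gamma|Y\le N^{c+1/2}.
\]
Let $b_i$ be the coefficient of $r^i$ in $\beta Q^2+\gamma Q$. Then $|b_i|\lesssim ZN^{-i}$, so \eqref{small} gives $|b_i|\le\M R^{-i}$ for $i\in\{i_0,i_0+1\}$. With $y=n_0/N$, smooth variation gives, for these two indices,
\[
N^ib_i=\beta Y^2\binom{2c}iy^{2c-i}+(\gamma Y-2y^c\beta Y^2)\binom ciy^{c-i}+o(Z).
\]
The matrix of the four binomial coefficients has determinant $\pm\binom c{i_0}\binom{2c}{i_0}\frac c{i_0+1}$. This is nonzero, because $c\notin\Z$ and $2c>\lceil c\rceil$. Hence $Z\le\M(N/R)^{i_0+1}\le N^{1/2}$. Now \eqref{small} applies to every $b_i$, so $|\beta Q^2+\gamma Q|\le\M$ on $[0,R]$. Thus $|\beta|\le\M W^{-2}$ and $|\gamma|\le\M W^{-1}$.
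\end{proof}

We follow the conventions of \cite[Section~2]{Le}. A \emph{nilsequence} is a $1$-bounded sequence $F(g(x)\Gamma)$, where $G/\Gamma$ has degree at most $s_0$, dimension at most $\log^C(1/\delta)$ and complexity at most $\M$, and $F$ is $\M$-Lipschitz. Let $G_{(s)}$ denote the lower central series. A nilsequence of step at most $s$ is \emph{pure} if $F(zy)=e(\xi(z))F(y)$ for $z\in G_{(s)}$, with a frequency $\xi$ of size at most $\M$. Products and translates of nilsequences are nilsequences. We use the following results.

\begin{enumerate}
\item[(N1)] \cite[Theorem~1.2]{LSS}. A $1$-bounded function on an interval with $U^{s_0+1}$ norm at least $\delta$ correlates with a nilsequence.
\item[(N2)] \cite[Theorem~4]{Le}. Let $F$ be as in a pure $s$-step nilsequence, with $\xi\ne0$. Let $g$ be a polynomial sequence in boundedly many variables, for a filtration of bounded degree. Suppose that the average of $F(g(\mathbf n)\Gamma)$ over $\prod_i[N_i]$ has size at least $1/\M$. Then either some $N_i\le\M$, or there are at most $\dim G$ horizontal characters $\eta$ of size at most $\M$ with two properties. The coefficient of each nonconstant monomial $\prod n_i^{k_i}$ in $\eta\circ g$ is $\prod N_i^{k_i}$-major. Also, $\xi([z_1,\dots,z_s])=0$ for all $z_1,\dots,z_s$ in their joint kernel.
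\item[(N3)] \cite[Appendix~A]{Le}. To any prescribed accuracy $1/\M$, a nilsequence of step at most $s$ is a sum of $\M$ pure ones.
\item[(N4)] \cite[Appendices~A and B]{Le}. Let $s\ge2$. Suppose that a pure $s$-step nilsequence in one variable has horizontal characters of size at most $\M$ with the two properties in (N2), for $N_1=W$. Then $[-CW,CW]$ splits into $\M$ progressions, on each of which the sequence agrees, to any prescribed accuracy $1/\M$, with a nilsequence of step at most $s-1$.
\end{enumerate}
Statement (N4) is the usual consequence of the factorization lemma. One writes $g=\eps g'\gamma$, with $\eps$ smooth, $\gamma$ rational and $g'$ in the joint kernel $G'$. One then freezes $\eps$ and $\gamma\Gamma$ on progressions and passes to $G'/G'_{(s)}$.

We also use that the indicator of a progression in an interval $I$ is within $\eps$ in $L^2(I)$ of a combination of linear phases with total mass $\eps^{-O(1)}$. So, in a correlation with a function of $L^2(I)$ norm at most $\M$, such an indicator may be replaced by a linear phase.

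\begin{proof}[Proof of Proposition~\ref{inverse}]
Define the dual functions $\mathcal D_i$ on $I_N$ by $\Lambda(f_0,f_1,f_2)=Y^{-1}\sum f_i\mathcal D_i$, where $\mathcal D_i$ does not involve $f_i$. Then $\|\mathcal D_i\|_p\lesssim1$. A function has \emph{type $s\ge1$} if it is a nilsequence of step at most $s$ on each cell. It has \emph{type $0$} if it is a $1$-bounded multiple of a linear phase on each cell.

Let $\mathbf C(s)$ be the statement that, under the hypotheses of the proposition, each $\mathcal D_i$ correlates with a function of type $s$. This lets us replace any $f_i$ by a function of type $s$, leaving the other two unchanged and keeping $|\Lambda|\ge1/\M$. The proposition follows from $\mathbf C(0)$: replace the two functions other than $f_i$, and fix $m$ by pigeonholing.

\emph{Proof of $\mathbf C(s_0)$.} Let $\mathcal D=\mathcal D_0$, so that $\Lambda(\overline{\mathcal D},f_1,f_2)\gtrsim\delta^2$. Truncating the unbounded functions at height $1/\delta$ changes them by $O(\delta^{p/2-1})$ in $L^2$. Apply Proposition~\ref{control} in a cyclic group large enough to avoid wrap-around. It shows that $\mathcal D'=\delta\mathcal D1_{|\mathcal D|\le1/\delta}$ has $U^{s_0+1}$ norm at least $\delta^C$, with $C$ independent of $p$. Fix $p$ large. Then the Gowers inner product with $\mathcal D$ at the vertex $0$, and $\mathcal D'$ at all other vertices, has size at least $\delta^C$.

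Consider the dual function of this inner product at a nonzero vertex, restricted to $I_N$. It is bounded, since $\|\mathcal D\|_1\lesssim1$. Insert its conjugate at that vertex, and use the Gowers--Cauchy--Schwarz inequality with $\|\mathcal D\|_{U^{s_0+1}}\lesssim\|\mathcal D\|_p$. We see that this dual function has $U^{s_0+1}$ norm at least $1/\M$. By (N1), we may put a nilsequence at that vertex. Do so at every nonzero vertex in turn, and then fix the differences. It follows that $\mathcal D$ correlates with a nilsequence times the indicator of an interval, and hence with a nilsequence.

\emph{$\mathbf C(s)$ implies $\mathbf C(s-1)$ for $s\ge1$.} By $\mathbf C(s)$ and (N3), there is a family of cells, of proportion at least $1/\M$, on each of which $\mathcal D_0$ has $L^2$ norm at most $\M$ and correlates with a pure nilsequence. It suffices to show that every subfamily containing half of these cells has a member on which $\mathcal D_0$ correlates with a function of type $s-1$.

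Let $\psi_0$ consist of these pure nilsequences on the subfamily, rotated to make the correlations positive, and let it vanish elsewhere. Then $|\Lambda(\psi_0,f_1,f_2)|\ge1/\M$. Two more uses of $\mathbf C(s)$ and (N3) give $\psi_1,\psi_2$, pure on each cell, with $|\Lambda(\psi_0,\psi_1,\psi_2)|\ge1/\M$.

Split the ranges of $x$ and $n$ into intervals of lengths $\eps W$ and $\eps R$, where $\eps=1/\M$ is small enough. For all but a proportion $O(\eps)$ of the resulting boxes, each of the three arguments stays in one cell. On each box $\phi$ is constant up to $O(\eps)$. Because of the average in $t$, replacing $m(n_0+r)$ by $m(n_0)+Q(r)$ costs $O(1/N)$. Choosing a box and translating, we get
\[
\Big|\E_{x\in[\eps W]}\E_{r\in[\eps R]}\E_{0\le t<L}\prod_{i=0}^2F_i\big(g(x+a_i(Q(r)-t))\Gamma\big)\Big|\ge1/\M.
\]
Here the three nilsequences are written on the product $G/\Gamma$ of their nilmanifolds, and $F_i$ has frequency $\xi_i$. The function $F_0$ comes from a cell of our subfamily.

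Suppose that $s\ge2$. If $\xi_0=0$, then $F_0$ descends to $G/G_{(s)}$ and we are done. Otherwise apply (N2) on $G^3$, with the filtration dilated by $\deg Q$, omitting $t$ in the polynomial case. Write each resulting character as $(\eta_0,\eta_1,\eta_2)$, and apply Lemma~\ref{arith} to $p_i=\eta_i\circ g$. It shows that the characters $\sum_i\eta_i$ and $\sum_ia_i\eta_i$ of $G$ have the first property in (N2), with $N_1=W$.

Let $G'$ be the joint kernel of all these characters of $G$. For $z\in G'$, both $(z,z,z)$ and $(z^{a_0},z^{a_1},z^{a_2})$ lie in the joint kernel in $G^3$. Take a commutator of $j$ elements of the second kind and $s-j$ of the first. Since $s$-fold commutators are multilinear,
\[
\sum_{i=0}^2a_i^j\,\xi_i([z_1,\dots,z_s])=0\qquad(j=0,1,2;\ z_1,\dots,z_s\in G').
\]
Hence $\xi_0([z_1,\dots,z_s])=0$. By (N4), $\mathcal D_0$ correlates on our cell with a nilsequence of step at most $s-1$ times the indicator of a progression. We replace the indicator by a linear phase.

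If $s=1$, the three sequences are multiples of polynomial phases $e(p_i)$. By (N2) for $G=\mathbb R$ and Lemma~\ref{arith}, the coefficient of $x^k$ in $p_0$ is $W^k$-major for $k\ge2$. So the cell splits into $\M$ progressions on which $e(p_0)$ is close to a multiple of a linear phase, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{keyfrac}]
Let $\Lambda^\tau$ be the form associated with $\nu^\tau$. Suppose that $|(\Lambda^0-\Lambda^\tau)(f_0,f_1,f_2)|\ge\delta$ for $1$-bounded $f_i$, and that $N\ge\M$. Let $\mathcal D$ be the dual function of this difference in the first position. It is bounded, and one of the two forms has size $\gtrsim\delta^2$ at $(\overline{\mathcal D},f_1,f_2)$. Proposition~\ref{inverse} gives a function $\psi$, with $\|\wh\psi\|_{L^1(\T)}\lesssim N^{\eps_0}\log N$, that correlates with $\mathcal D$. By Plancherel's theorem and Lemma~\ref{expsum},
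\[
1/\M\le|(\Lambda^0-\Lambda^\tau)(\psi,f_1,f_2)|\lesssim N^{\eps_0-\chi_0}\log N.
\]
Thus $N\le\M$ in any case. In other words, $|\Lambda^0-\Lambda^\tau|\lesssim\delta_N\coloneqq\exp(-\log^\chi N)$ on $1$-bounded functions.

It remains to remove $L$. Let $f_0,f_1,f_2$ be $1$-bounded and supported in $[-Ch(N),Ch(N)]$, and put $\rho=\delta_N^{1/3}$. Define $f_i^*(y)=f_i(k)$ if $|y-Lk|\le\rho L$ for an integer $k$, and $f_i^*(y)=0$ otherwise. Let $K(k)=\sum_x\prod_if_i(x+a_ik)$, and define $K^*$ likewise. If $K^*(m)\ne0$, then $am$ and $bm$ are within $2\rho L$ of $L\Z$. Since $\gcd(a,b)=1$, the integer $m$ is within $O(\rho L)$ of $L\Z$. It follows that, for $|m'|\le L/2$,
\[
K^*(Lk+m')=K(k)\kappa(m'),\qquad\kappa(m')=|\{x:|x+a_im'|\le\rho L\text{ for }i=0,1,2\}|.
\]
With $\kappa_0=\sum_{m'}\kappa(m')\simeq\rho^2L^2$, we obtain
\[
\E_{0\le t<L}K^*(m(n)-t)=\frac{\kappa_0}L\Big(K(\lfloor h(n)\rfloor)+O\big(h(N)1_{\|h(n)\|\le3\rho}\big)\Big).
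\]
By the Erd\H os--Tur\'an inequality and the bounds for $s^\tau$ in Lemma~\ref{expsum}, the proportion of $n$ with $\|h(n)\|\le3\rho$ is $O(\rho+N^{-\chi})$. By duality, the norm in the proposition is $O(\rho^{-2}\delta_N+\rho+N^{-\chi})$.
\end{proof}

In the polynomial case we need the following consequences.

\begin{proposition}\label{single}
In the polynomial case, let $f,g$ be supported in an interval $I$ with $|I|\simeq D^k$.
\begin{enumerate}
\item[(i)] If $\|f\|_{L^2(I)}\lesssim1$, $\|f\|_{u(I)}\le\eta<1/2$ and $|g|\le1$, then $\|A_{\nu_k}(f,g)\|_{\ell^1}\lesssim\exp(-\log^\chi(1/\eta))\,|I|$.
\item[(ii)] If $k\ge w^2$, then $\|A_{\nu_k}(f,g)-A_{\wt\nu_k}(f,g)\|_{\ell^1}\lesssim\exp(-\log^\chi w)\,\|f\|_{\ell^2}\|g\|_{\ell^2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $N=2^k$. Let $\mathbf I(p)$ be the following statement, for every ordering of the indices: if $\|f_1\|_p\le1$, if $f_0,f_2$ are $1$-bounded, and if $|\Lambda(f_0,f_1,f_2)|\ge\delta$, then $\|f_1\|_{u(I_N)}\ge1/\M$. The conclusion is trivial when $N\le\M$, so Proposition~\ref{inverse} gives $\mathbf I(p)$ for large $p$. Part (i) is $\mathbf I(2)$. It therefore suffices to show that $\mathbf I(pp_0'/2)$ implies $\mathbf I(p)$ for $p\ge2$, where $p_0$ is the exponent of Lemma~\ref{linear}(iii).

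Interpolating that lemma with the $L^\infty$ bound gives $\|\mathcal D_0\|_{pp_0'/2}\lesssim1$. We have $\Lambda(\overline{\mathcal D_0},f_1,f_2)\gtrsim\delta^2$. This persists when $f_1$ is truncated at height $\delta^{-C}$, as the discarded part is small in $L^{p_0}$. So $\|\mathcal D_0\|_{u(I_N)}\ge1/\M$. This means that, in the original triple, $f_0$ can be replaced by a linear phase restricted to an interval. Do the same for $f_2$, and fix $m$. We obtain $\mathbf I(p)$.

For (ii), truncation and Lemma~\ref{linear}(iii) reduce matters to $1$-bounded $f,g$, with $|I|$ in place of the product of norms. Let $\wt\Lambda$ be the form associated with $\wt\nu_k$. Suppose that $|(\Lambda-\wt\Lambda)(f_0,f,g)|\ge\delta\ge1/w$ with $|f_0|\le1$, and let $\mathcal D$ be the dual function of the difference. One of $\Lambda,\wt\Lambda$ has size $\gtrsim\delta^2$ at $(\overline{\mathcal D},f,g)$. In the first case $\|\mathcal D\|_{u(I_N)}\ge1/\M$. In the second case use \eqref{transl} with $s=k-\lceil C\log(1/\delta)\rceil$, and pigeonhole a translate and an interval of length $\simeq D^s$. Then $\mathbf I(2)$ for $\nu_s$ gives the same conclusion. After replacing the cutoff to an interval by a linear phase, Plancherel's theorem gives $\|\wh\nu_k-\wh{\wt\nu}_k\|_\infty\ge1/\M$. This norm is $O(w^{-\chi})$, by Lemma~\ref{linear}(i) with $R=w$. Hence $w\le\M$, as required.
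\end{proof}

\section{Reducing the number of scales}\label{few}
In this section and the next we are in the polynomial case. Let $Y_k=100(D+1)^2C_0D^k$. For $t\in\{0,1\}$, the intervals
\[
\Z\cap Y_k\Big(i+\frac{(-1)^kt}{D+1}+[0,1)\Big),\qquad i\in\Z,\ k\ge0,
\]
form a nested grid. We call $k=k(I)$ the \emph{scale} of such an interval $I$. Let $I^\circ$ be the set of points of $I$ at distance at least $|I|/(4D)$ from its complement. For all $x$ and $k$, one of the two grids has an interval $I$ of scale $k$ with $x\in I^\circ$. Fix one grid.

For a large integer $j$ and a large constant $C_3$, put
\[
\lambda=\lambda_j=2^{-j},\quad w=\lceil\exp(j^{C_3})\rceil,\quad\eta=\eta_j=\exp(-j^{C_3^2}),\quad M=\eta_{j+1}^{-3},\quad\ell=\log M.
\]
We take $C_3\chi>1$, with $\chi$ from Proposition~\ref{single}. For each fixed $A$ and all large $j$, we then have
\begin{equation}\label{param}
\ell^A\le\lambda^{-1},\qquad\exp(-\log^\chi w)\le\lambda^A,\qquad\exp(-\log^\chi(\eta^{-1/5}))\le w^{-3},\qquad\exp(\ell^A)\le2^w.
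\end{equation}
The \emph{length} of a trigonometric polynomial is the least $n$ for which it can be written as $\sum_{i\le n}c_ie_{\xi_i}$ with $|c_i|\le1$.

\begin{proposition}\label{fewscales}
Fix $A\ge1$, let $j$ be large, and put $\eps=\lambda^A$. Let $I$ be a grid interval, let $u$ have length at most $M$ with $\|u\|_{L^2(I)}\lesssim1$, and let $|g|\le1$. Let $s\ge w^2$. For each grid interval $J\subset I$ of scale $s$, let $\mathcal K_J$ be a set of integers in $[s+w,k(I)-w]$. Then there are subsets $\mathcal K_J'\subset\mathcal K_J$ with $|\mathcal K'_J|\le\eps^{-C}$, and a set $E$ with $|E|\lesssim\eps|I|$, such that
\[
\max_{k\in\mathcal K_J}|A_{\nu_k}(u,g)(x)|\le\max_{k\in\mathcal K_J'}|A_{\wt\nu_k}(u,g)(x)|+O(\eps)\qquad(x\in J\setminus E).
\]
\end{proposition}

Fix $r\in(2,p_0')$. The proof needs two lemmas. Both use the Rademacher--Menshov inequality: the partial sums of $n$ orthogonal functions $F_i$ have $2$-variation of $L^2$ norm $O(\log(2n)\|\sum_iF_i\|_2)$.

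\begin{lemma}\label{arcs}
Let $\Omega\subset\T$ be a union of $n$ disjoint arcs. Let $\kappa\colon\Omega\to[0,\infty)$ be affine on each arc, with the same slope $\gamma\ne0$, and let $E_k=\{\kappa\le D^{-k}\}$. Then $\|\mathcal V^r(\Pi[1_{E_k}]g)\|_{\ell^2}\lesssim\log^2(2n)\|g\|_{\ell^2}$.
\end{lemma}
\begin{proof}
We may restrict $k$ to a finite range. Call $k$ exceptional if it is an endpoint of this range, or if $D^{-k}$ is within a factor $10^3D$ of the value of $\kappa$ at an endpoint of an arc. There are $O(n)$ such $k$. The Rademacher--Menshov inequality handles them and their neighbours.

Let $[k^-,k^+]$ be a maximal run of other scales. The set $E_{k^-}\setminus E_{k^+}$ meets only arcs on which $\inf\kappa\le10^{-3}D^{-k^+}$ and $\sup\kappa\ge10^3D^{-k^-}$. For each such arc, take the nearby zero of the affine extension of $\kappa$. These zeros are $500D^{-k^-}/|\gamma|$-separated. If $R_k$ is their $D^{-k}/|\gamma|$-neighbourhood, then
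\[
E_k\setminus E_{k^+}=R_k\cap(E_{k^-}\setminus E_{k^+})\qquad(k^-\le k\le k^+).
\]
Apply Theorem~\ref{multi} to $\Pi[1_{E_{k^-}\setminus E_{k^+}}]g$. These functions are orthogonal for different runs, so we may sum in $\ell^2$ over the runs.
\end{proof}

For functions $U,V$ with values in a space $L^2(\varrho)$, we write $A_\nu(U,V)=\int A_\nu(U^z,V^z)\,d\varrho(z)$. If $\nu\ge0$, then $|A_\nu(U,V)|\le A_\nu(|U|,|V|)$, where $|\cdot|$ is the Hilbert space norm.

\begin{lemma}\label{factor}
Let $u=\sum_{\xi\in\Xi}c_\xi e_\xi$, where $\Xi\subset|I|^{-1}\Z/\Z$, $|\Xi|\le M^6$ and $\sum|c_\xi|^2\lesssim1$. Let $\|g\|_{\ell^2}^2\le|I|$ and $s\ge w^2$. There are $L^2(\varrho)$-valued functions $U_k,V_k$ with
\[
\|\mathcal V^r(U_k)\|_{L^2(I)}+\|\mathcal V^r(V_k)\|_{L^2(I)}\lesssim\ell^C
\]
such that, for both choices of $\omega$,
\[
\Big\|\sup_{k\ge s+w}|A_{\omega_k}(u,g)-A_{\omega_s}(U_k,V_k)|\Big\|_{L^2(I)}\lesssim M^{-1}.
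\]
\end{lemma}
\begin{proof}
Let $R=M^C$ with $C$ large, and let $\rho=2^{-w/2}D^{-s}$.

\emph{Clusters.} Join $\xi,\xi'\in\Xi$ by an edge if $a(\xi-\xi')\in\Theta_R+\Theta_R+[-2\rho,2\rho]$. We partition $\Xi$ into clusters of radius $O(\ell)$, using $O(\ell)$ colours, so that no edge joins two clusters of the same colour. To do this, grow a ball about a vertex until adding the next layer would at most double its size. Make the ball a cluster, set that layer aside, delete both, and continue. This colours at least half of the vertices. Repeat with a new colour on those set aside.

For a cluster $\mathcal C$ with centre $\xi_{\mathcal C}$, let
\[
\Omega_{\mathcal C}=\{\zeta\in\T:a\xi+b\zeta\in\Theta_R+[-\rho,\rho]\text{ for some }\xi\in\mathcal C\}.
\]
These sets are disjoint for clusters of one colour. For $\xi\in\mathcal C$ and $\zeta\in\Omega_{\mathcal C}$, following a path from the centre gives
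\[
a(\xi_{\mathcal C}-\xi)=\vartheta_1+\alpha(\xi),\qquad a\xi_{\mathcal C}+b\zeta=\vartheta_2+\beta(\zeta).
\]
Here $|\alpha|,|\beta|\lesssim\ell\rho$, and $\vartheta_1,\vartheta_2$ are rationals with denominators at most $R^{O(\ell)}\le2^{w/20}$. Since $\rho\le2^{-w^2}$, these representations are unique, and so is the representation
\begin{equation}\label{coord}
a\xi+b\zeta=\vartheta+\beta(\zeta)-\alpha(\xi),\qquad\vartheta\in\Theta_{2^{w/10}},
\end{equation}
as such a rational plus $O(\ell\rho)$. The set $\Omega_{\mathcal C}$ consists of $M^{O(1)}$ arcs, on each of which $\beta$ is affine with slope $b$. For $\xi\in\mathcal C$ define
\[
\Sigma_k(\xi,\zeta)=1_{\Omega_{\mathcal C}}(\zeta)\,\wh\Phi\big(D^k(\beta(\zeta)-\alpha(\xi))\big).
\]

\emph{Separating the variables.} For each cluster, split $\mathbb R$ at a median of the values of $\alpha$, and repeat in each of the two resulting open intervals that still contains such a value. This gives a binary tree of depth $O(\ell)$, whose nodes are intervals with a pivot $\pi$. For each $\xi$ and almost every $\zeta$, exactly one node contains both $\alpha(\xi)$ and $\beta(\zeta)$ and satisfies $\alpha\le\pi<\beta$ or $\beta<\pi\le\alpha$. For the first orientation,
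\[
\wh\Phi(D^k(\beta-\alpha))=\int_0^\infty\!\!\int_0^\infty(\wh\Phi)''(t_1+t_2)\,1_{\pi-\alpha\le t_1D^{-k}}\,1_{\beta-\pi\le t_2D^{-k}}\,dt_1\,dt_2,
\]
and the second is symmetric. Fix a colour, a depth and an orientation. The sets of $\xi$ belonging to different nodes are then disjoint, and so are the sets of $\zeta$. Give the nodes independent random signs, so that averaging removes the cross terms. We obtain
\begin{equation}\label{schur}
\Sigma_k(\xi,\zeta)=\int\epsilon^z(\xi)1_{F_k^z}(\xi)\cdot\wt\epsilon^{\,z}(\zeta)1_{E_k^z}(\zeta)\,d\varrho(z).
\end{equation}
Here $\varrho\ge0$ has mass $O(\ell^2)$, and $\epsilon^z,\wt\epsilon^{\,z}$ are $1$-bounded and independent of $k$. The sets $F_k^z\subset\Xi$ decrease with $k$, and the $E_k^z$ are as in Lemma~\ref{arcs} with $n=M^{O(1)}$. Put
\[
U_k^z=\Pi[\epsilon^z1_{F_k^z}]u,\qquad V_k^z=\Pi[\wt\epsilon^{\,z}1_{E_k^z}]g.
\]
The variation bounds follow from the Rademacher--Menshov inequality, Lemma~\ref{arcs} and Minkowski's inequality.

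\emph{The error.} By \eqref{schur},
\[
A_{\omega_k}(u,g)-A_{\omega_s}(U_k,V_k)=\sum_\xi c_\xi e_\xi\cdot\Pi\big[\wh\omega_k(\theta)-\wh\omega_s(\theta)\Sigma_k(\xi,\zeta)\big]g,
\]
where $\theta=a\xi+b\zeta$ and $\zeta$ is the multiplier variable. Fix $\xi$. Let $\Psi(\theta)=S_\omega(\vartheta)$ if $\|\theta-\vartheta\|\le\rho$ for some $\vartheta\in\Theta_R$, and let $\Psi(\theta)=0$ otherwise. Split the multiplier as
\[
(\wh\omega_k-\wh\omega_k^R)+(\wh\omega_k^R-\Psi\Sigma_k)+(\Psi-\wh\omega_s)\Sigma_k.
\]
The first term has maximal norm $O(R^{-\chi})$, by Lemma~\ref{linear}(i). By Poisson summation and the uniqueness in \eqref{coord}, the second is $O(R^2(D^k\rho)^{-1})$. This sums over $k\ge s+w$ to $O(R^22^{-w/2})$.

The third term is also $O((D^k\rho)^{-1})$ where $|\beta-\alpha|>\rho$. The set where $|\beta-\alpha|\le\rho$ does not depend on $k$. On it, \eqref{coord} gives $\wh\omega_s(\theta)=S_\omega(\vartheta)+O(2^{-w/2})$, and so $\Psi-\wh\omega_s=O(R^{-\chi})$. The multipliers $\Sigma_k(\xi,\cdot)$ have maximal norm $O(\ell^C)$, by \eqref{schur} and Lemma~\ref{arcs}. Summing over $\xi$, we find that the error is $O(M^3\ell^CR^{-\chi})=O(M^{-1})$.
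\end{proof}

\begin{proof}[Proof of Proposition~\ref{fewscales}]
Multiply $u$ by a smooth cutoff on $I$ that equals $1$ at distance at least $|I|/M$ from the endpoints. Expand the product in its Fourier series on $I$, and keep the frequencies within $M^4/|I|$ of those of $u$. This leaves $O(M^5)$ terms, with uniform error $O(M^{-2})$. Put in $E$ all $J$ within $2|I|/M$ of the endpoints. On the remaining $J$, we may replace $u$ by the new polynomial and $g$ by $g1_I$.

Apply Lemma~\ref{factor}, and put in $E$ the points where either of its errors exceeds $\eps$. Let $\mathcal V=\mathcal V^r(U_k)+\mathcal V^r(V_k)$, and let $3J$ be the union of $J$ and its two neighbours. Also put in $E$ each $J$ with $\|\mathcal V\|_{L^2(3J)}>1/\eps$. So far $|E|\lesssim\eps|I|$.

Fix a remaining $J$ and $t\in(0,1)$. Split $\mathcal K_J$ greedily into consecutive blocks $\mathcal K_1,\dots,\mathcal K_n$, each maximal subject to
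\[
\|O_i\|_{L^2(3J)}\le t,\qquad O_i=\max_{k,k'\in\mathcal K_i}\big(|U_k-U_{k'}|+|V_k-V_{k'}|\big).
\]
For $i<n$, adding the next scale to $\mathcal K_i$ makes this norm exceed $t$. The $\ell^r$ norm of these enlarged oscillations is pointwise $O(\mathcal V)$. Minkowski's inequality thus gives $n\lesssim(\eps t)^{-r}$. For $k,k'\in\mathcal K_i$, positivity gives
\[
|A_{\nu_s}(U_k,V_k)-A_{\nu_s}(U_{k'},V_{k'})|\le A_{\nu_s}(O_i,\mathcal V)+A_{\nu_s}(\mathcal V,O_i).
\]
Split $\mathcal V$ at a height $K$. For the bounded part, dominate the maximum over $i$ by the $\ell^{p_0'}$ norm. For the other part, use $O_i\lesssim\mathcal V$. By Lemma~\ref{linear}(iii), the maximum over $i$ of the right-hand side has $L^1(J)$ norm
\[
\lesssim Ktn^{1/p_0'}+\eps^{-3}K^{1-2/p_0}.
\]
Since $p_0<2$ and $r<p_0'$, we can choose first $K=\eps^{-C}$ and then $t=\eps^{C'}$ to make this $O(\eps^2)$. Then $n\le\eps^{-O(1)}$.

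Let $\mathcal K_J'$ consist of one scale from each block. By Proposition~\ref{single}(ii), Cauchy--Schwarz in $z$ and \eqref{param},
\[
\sum_{k\in\mathcal K'_J}\|A_{\nu_s}(U_k,V_k)-A_{\wt\nu_s}(U_k,V_k)\|_{L^1(J)}\lesssim n\eps^{-2}\exp(-\log^\chi w)\lesssim\eps^2.
\]
Markov's inequality completes the proof.
\end{proof}

\section{The maximal estimate}\label{max}
We now prove Proposition~\ref{keypoly}. Fix a grid interval $I_0$. For a grid interval $I\subset I_0$ and a trigonometric polynomial $p$, put
\[
\mathcal E_I^j(p)=\|f-p\|_{L^2(I)}^2+\eta_j^2\operatorname{length}(p).
\]
This functional attains its minimum, which is at most $1$. We define $p_I^j$ from the top down, assigning the polynomial $0$ to the parent of $I_0$. The interval $I$ inherits its parent's polynomial $p$ if $\mathcal E^j_I(p)\le\min\mathcal E_I^j+\lambda_j^2$. Otherwise we call $I$ \emph{$j$-stopping}, and we let $p_I^j$ be a minimizer.

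The sum of $|I|\,\mathcal E_I^j(p_I^j)$ over the intervals of one scale is unchanged by inheritance. It drops by at least $\lambda_j^2|I|$ at each stopping interval. Hence
\begin{equation}\label{packing}
\sum_{I\ j\text{-stopping}}|I|\le\lambda_j^{-2}|I_0|.
\end{equation}
Also $p_I^j\to f$ on $I$ as $j\to\infty$, because $f$ agrees on $I$ with a polynomial of length at most $|I|$.

\begin{lemma}\label{level}
Let $\gamma=1/(4C_1)$ and let $j$ be large. Outside a set of size $O(\lambda^\gamma|I_0|)$, we have
\[
|A_{\nu_{k(I)}}(p_I^{j+1}-p_I^j,g)(x)|\lesssim\lambda^\gamma\qquad\text{whenever $I\subset I_0$ and $x\in I^\circ$.}
\]
\end{lemma}
\begin{proof}
Call $I$ a \emph{top} if $I=I_0$, or if $I$ or one of its siblings is $j$- or $(j+1)$-stopping. Assign each interval to the smallest top containing it. This partitions the intervals into trees. By \eqref{packing}, the tops have total length $O(\lambda^{-2}|I_0|)$. So it suffices to treat one tree $\mathcal T$, with top $I_{\mathcal T}$, using an exceptional set of size $O(\lambda^{2+\gamma}|I_{\mathcal T}|)$.

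Every member of $\mathcal T$ is a union of minimal members, which we call leaves. The polynomial $u=p_I^{j+1}-p_I^j$ is the same for all $I\in\mathcal T$. It has length at most $M$, and $\|u\|_{L^2(I)}\lesssim1$ for $I\in\mathcal T$.

\emph{Step 1: splitting $u$ on the leaves.} Call $k$ \emph{special} if $k=0$, or if $M^{-4}\le Y_k\|\xi-\xi'\|\le M^4$ for two frequencies $\xi,\xi'$ of $u$. There are at most $M^3$ special scales; list them as $k^{(0)}<k^{(1)}<\cdots$. For $I\in\mathcal T$, let $\iota(I)$ be the largest $i$ with $k^{(i)}\le k(I)$.

Fix a leaf $J$, and let $J^-$ denote any grid subinterval of $J$ of scale $k^{(\iota(J))}$. If $k(J)$ is special, expand $u$ in its Fourier series on $J$. If not, merge the frequencies of $u$ at mutual distance less than $M^{-4}/|J|$; the surviving frequencies are then $\gtrsim M^4/|J^-|$ apart. In both cases
\[
u=\sum_\xi b_\xi e_\xi+O(M^{-3})\quad\text{on }J,
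\]
with $1/|J^-|$-separated frequencies. The cross terms between the $b_\xi e_\xi$ have total size $O(M^{-2})$, both in $L^2(J)$ and in $L^2(J^-)$. In particular $\sum|b_\xi|^2\lesssim1$.

Let $v_J$ be the sum of the terms with $|b_\xi|>\eta^{1/2}$. It has length $O(1/\eta)$. For $i\in\{j,j+1\}$, compare the near-minimizer $p_J^i$ with $p_J^i+zv_J$, where $|z|=1/2$. This gives, in $L^2(J)$,
\[
|\langle f-p_J^i,v_J\rangle|\le\tfrac14\|v_J\|^2+O(\lambda^2).
\]
Since $\langle u,v_J\rangle=\|v_J\|^2+O(M^{-1})$, we conclude that $\|v_J\|_{L^2(J)}\lesssim\lambda$.

Define $r$ on each leaf as the sum of the terms with $|b_\xi|\le\eta^{1/2}$, and put $v=u-r$. Extend both by zero outside $I_{\mathcal T}$. Then
\begin{equation}\label{split}
\|v\|_{L^2(J)}\lesssim\lambda,\qquad|r|\lesssim M,\qquad\|r\|_{L^2(J^-)}\lesssim1,\qquad\|r\|_{u(J^-)}\lesssim\eta^{1/4}.
\end{equation}
For the last bound, apply H\"older's inequality with exponents $4$ and $4/3$ to $\sum_\xi|b_\xi|\min(1,(|J^-|\,\|\xi-\theta\|)^{-1})$, and use the separation of the frequencies.

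\emph{Step 2: choosing a common bottom scale.} For a dyadic block $B$ of nonnegative integers, let $E_B$ be the union of the leaves $J$ with $\iota(J)\in B$. Only blocks contained in $[0,M^3]$ occur below, so $\sum_B1_{E_B}\lesssim\ell$. For $I\in\mathcal T$, partition $\{0,\dots,\iota(I)\}$ into $O(\ell)$ dyadic blocks. The corresponding sets $E_B$ cover $I$. Put $\beta=\lambda^{6C_1+4}$, and let $B(I)$ be the last of these blocks with $|E_B\cap I|>\beta|I|$. It exists because $\beta\ell$ is small.

Let $r^B$ be the restriction of $r$ to the leaves with $\iota(J)\le\max B$. On $I$ we have
\[
|u-r^{B(I)}|\le|v|+\sum_{B'}|r|1_{E_{B'}},
\]
where $B'$ runs over the blocks of the partition that follow $B(I)$. By \eqref{split}, $\E_I|v|\lesssim\lambda$ and $\E_I|r|1_{E_{B'}}\lesssim\beta^{1/2}$. Apply Lemma~\ref{linear}(ii) to $|v|$ with $K=\lambda^{-2\gamma}$, and to each $|r|1_{E_{B'}}$ with $K=\lambda^{-3}$. Discard the set
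\[
\{\mathcal M_{\lambda^{-2\gamma}}|v|>\lambda^\gamma\}\cup\bigcup_{B}\{\mathcal M_{\lambda^{-3}}(|r|1_{E_{B}})>\lambda\},
\]
which has size $O((\lambda^{2+2\gamma}+\ell\lambda^4)|I_{\mathcal T}|)$. At all other points, and for both choices of $\omega$,
\begin{equation}\label{negl}
|A_{\omega_{k(I)}}(u-r^{B(I)},g)(x)|\lesssim\lambda^\gamma\qquad\text{if $I\in\mathcal T$ and $\operatorname{dist}(x,\Z\setminus I)>C_0D^{k(I)}$.}
\end{equation}

Let $\mathcal T_B=\{I\in\mathcal T:B(I)=B\}$. Its maximal members $I^*$ have total length at most $|E_B|/\beta$. Summed over $B$, this is $O(\ell|I_{\mathcal T}|/\beta)$. Put $\eps=\lambda^4\beta$. It remains to fix $B$ and $I^*$, and to treat the members of $\mathcal T_B$ inside $I^*$ with a further exceptional set of size $O(\eps|I^*|)$.

\emph{Step 3: the remaining scales.} Put $k_B=k^{(\max B)}$ and $s=k_B+w^2$. All members of $\mathcal T_B$ have scale at least $k_B$. The last two bounds in \eqref{split} hold for $r^B$ on every interval of length at least $Y_{k_B}$. So Proposition~\ref{single}(i) and \eqref{param} give
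\begin{equation}\label{unif}
\|A_{\nu_k}(r^B,g')\|_{L^1(I')}\lesssim w^{-3}\qquad(k\ge k_B,\ |I'|=Y_k,\ |g'|\le1)
\end{equation}
for arbitrary intervals $I'$. There are $O(w^2)$ scales in $[k_B,k(I^*)]$ outside $[s+w,k(I^*)-w]$. For these, \eqref{negl}, \eqref{unif} and Markov's inequality suffice.

For each grid interval $J\subset I^*$ of scale $s$, let $\mathcal K_J$ consist of the scales $k(I)\in[s+w,k(I^*)-w]$ with $I\in\mathcal T_B$ and $I^\circ\cap J\ne\emptyset$. Apply Proposition~\ref{fewscales} to $u$ on $I^*$. Estimate \eqref{negl} applies at each of these scales to all undiscarded points of $J$. We are therefore left with $A_{\wt\nu_k}(r^B,g)$ for $k\in\mathcal K_J'$. Now
\[
A_{\nu_s*\sigma_k}(r^B,g)(x)=\sum_t\sigma_k(t)\,A_{\nu_s}\big(r^B,g(\cdot+(b-a)t)\big)(x+at).
\]
Hence \eqref{transl} and \eqref{unif} give
\[
\sum_{k\in\mathcal K'_J}\|A_{\wt\nu_k}(r^B,g)\|_{L^1(J)}\lesssim\eps^{-C}(w^{-3}+M2^{-w})\lesssim\eps^2.
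\]
A last use of Markov's inequality proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{keypoly}]
Choose $j_0$ so large that Lemma~\ref{level} holds for $j\ge j_0$ and $C\sum_{j\ge j_0}\lambda_j^\gamma\le\eps/2$. Put $\kappa=\lambda_{j_0}^2\eta_{j_0}^2/2$. Apply the lemma, for all $j\ge j_0$, to every interval $I_0$ of scale $k_1$ in both grids. The exceptional points have upper density at most $\eps$.

Let $x$ be any other point, and let $k\le k_1$ satisfy the uniformity condition in the proposition. Choose $I$ of scale $k$ with $x\in I^\circ$. A minimizer of $\mathcal E^{j_0}_{I'}$ has length at most $\eta_{j_0}^{-2}$. So for every grid interval $I'$ with $I\subset I'\subset I_0$,
\[
\min\mathcal E_{I'}^{j_0}\ge\mathcal E_{I'}^{j_0}(0)-2\kappa\eta_{j_0}^{-2}=\mathcal E_{I'}^{j_0}(0)-\lambda_{j_0}^2.
\]
Thus $p_I^{j_0}=0$, and $f=\sum_{j\ge j_0}(p_I^{j+1}-p_I^j)$ on $I$. Summing the bounds of Lemma~\ref{level} gives $|A_{\nu_k}(f,g)(x)|\le\eps$.
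\end{proof}

\section{Concluding the proofs of the theorems}\label{fin}
We may assume that $f$ and $g$ are $1$-bounded. We keep the notation $B_N^\tau$ and $A_\nu$ for the corresponding operators on $X$.

\begin{proof}[Proof of Theorem~\ref{frac}]
Replacing $T$ by a power, we may assume $\gcd(a,b)=1$. Apply Proposition~\ref{keyfrac} along each orbit, and integrate in $x$ and $\tau$. With $z_m(x)=f(T^{am}x)g(T^{bm}x)$, we get
\[
\Big\|B_N^0(f,g)-\int\phi(t)\,z_{\lfloor h(Nt)\rfloor}\,dt\Big\|_{L^1_\mu(X)}\lesssim\exp(-\log^\chi N).
\]
This is summable over $N=2^k$, so the difference tends to $0$ almost everywhere along these scales.

By \cite{B90}, for almost every $x$ the sequence $z_m(x)$ has a Ces\`aro limit $z(x)$. The functions $y\mapsto z_{\lfloor h(N)y\rfloor}(x)$ then tend weak-$*$ to the constant $z(x)$. The images of $\phi(t)\,dt$ under $t\mapsto h(Nt)/h(N)$ have densities that converge in $L^1$, because these maps tend to $t^c$ in $C^1[1,2]$. So the integral above tends to $z(x)$. Lemma~\ref{lac} completes the proof.
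\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
By passing to the factor generated by $f,g$ and taking its ergodic decomposition, we may assume that $T$ is ergodic. We treat separately the projection of $f$ to the Kronecker factor and the remainder.

If $f\circ T=e(\xi)f$, convergence follows from Bourgain's polynomial ergodic theorem \cite{B89}, applied to the function $g(x)e(y)$ and the map $(x,y)\mapsto(T^bx,y+a\xi)$ on $X\times\T$. His $L^2$ maximal inequality extends this to the closed span of the eigenfunctions.

Now let $f$ be orthogonal to all eigenfunctions. The uniform Wiener--Wintner theorem \cite{B90,As} states that $\sup_\xi|\E_{n\in[N]}f(T^{\pm n}x)e(n\xi)|\to0$ almost everywhere. Fix $\eps>0$, and take $\kappa$ from Proposition~\ref{keypoly}. Let $X_{k_0}$ be the set of $x$ such that $n\mapsto f(T^nx)$ has $u(I)$ norm at most $\kappa$ for every interval $I\ni0$ with $|I|\ge2^{k_0}$. Then $\mu(X_{k_0})\to1$ as $k_0\to\infty$. By Proposition~\ref{keypoly}, every orbit visits the set
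\[
\Big\{x\in X_{k_0}:\max_{k_0\le k\le k_1}|A_{\nu_k}(f,g)(x)|>\eps\Big\}
\]
with upper density at most $\eps$. So this set has measure at most $\eps$. Let $k_1\to\infty$, then $k_0\to\infty$, and then $\eps\to0$. We get $A_{\nu_k}(f,g)\to0$ almost everywhere for every $\phi\in\mathscr C$, and Lemma~\ref{lac} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{powers}]
Theorems~\ref{frac} and \ref{poly} cover $c\ge1$. If $0<c<1$, then $\lfloor n^c\rfloor=\lfloor(n+\tau)^c\rfloor$ for all but $O(N^c)$ integers $n\in[N,2N]$. The estimate of Proposition~\ref{keyfrac} is then immediate, and the proof of Theorem~\ref{frac} applies unchanged.
\end{proof}

\end{document}
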